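\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title{\Large\textsc{The Optimal Convergence Exponent in Cardy's Formula for the Flower Models}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\footnotesize {\bf Abstract:} The flower models of Chayes and Lei are locally correlated relatives of bond percolation on the triangular lattice. We show that at mesh $N^{-1}$ their crossing probabilities and Cardy--Carleson functions lie within $O(N^{-1+\eps})$ of the conformally invariant limits, in any piecewise $C^2$ domain without reflex corners. The exponent $1$ cannot be improved. The result holds on the whole parameter range $0\le s\le\frac13$ and for every periodic arrangement with $120^\circ$ symmetry, and flowers may share petals. The main tool is a Liouville theorem for SLE$_6$ martingale observables, which takes the place of an exact discrete Cauchy--Riemann equation.}

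{\footnotesize {\bf Keywords:} Cardy's formula, Universality, Rate of convergence, Critical percolation.}
\end{quote}

\section{Introduction}
\subsection{Introductory Remarks}

Smirnov's proof \cite{Smir} of Cardy's formula \cite{Cardy} depends on an exact symmetry of site percolation on the triangular lattice. To test universality, Chayes and Lei \cite{CL} introduced models in which certain hexagons, the irises of flowers, may be split into a blue half and a yellow half. Each of three splittings has probability $s$ and represents a single bond of the triangular lattice. Their main theorem asserts convergence of the Cardy--Carleson functions when $s\le 3-2\sqrt2$, the flowers are disjoint, and their arrangement is periodic with $60^\circ$ symmetry.

Binder, Chayes and Lei went on to obtain convergence to SLE$_6$ \cite{BCL1} and an error bound $N^{-\psi}$ with an unspecified $\psi>0$ \cite{BCL2}. See \cite{BR} for the corresponding rate for interfaces. For the site model $s=0$, Mendelson, Nachmias and Watson \cite{MNW} gave explicit exponents, which depend on the angles of the domain and are smaller than $\frac23$. More recently Cardy's formula has been proved for Voronoi percolation \cite{OV} and for bond percolation on the square lattice \cite{OS}, and the latter model has been compared with the other periodic isoradial ones \cite{HM}.

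In this paper we determine the exponent for the flower models. The error is $O(N^{-1+\eps})$, and rounding a marked point to the lattice already causes an error of order $N^{-1}$. We also remove the restriction on $s$ and weaken the conditions on the arrangement. No result of \cite{CL} is assumed.

\subsection{Background and Outline of the Proof}

Put $\tau=e^{2\pi i/3}$. For a simply connected domain with three marked boundary points, let $\varphi$ be the conformal map onto the triangle with vertices $\tau,\tau^2,\tau^3$ which sends the marks to the vertices. The \emph{Cardy--Carleson functions} $h_1,h_2,h_3$ are the barycentric coordinates of $\varphi$. They have lattice versions $H_j$, and one wants to compare $F=\sum\tau^jH_j$ with $\varphi$. For the site model, the discrete contour integrals of $F$ vanish exactly \cite{KhS}. Around a flower they do not (Remark \ref{fail}), and our task is to show that the defect is very small.

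We first represent the model as fair site percolation on a random triangulation. This makes available an orthogonality identity found in \cite{OV}. The plan of deducing Cardy's formula from that identity, through the smallness of sums along large closed circuits, is also due to \cite{OV}. We carry it out by a different and shorter argument on a cylinder (Sections 3 and 4). This yields convergence without a rate.

The main step is Section 5, where we show that the discrete $\dbar$--derivative of $F$ at distance $r$ from the boundary is $O(r^{-2+\eps})$. Otherwise a renormalized limit of it would be a nonzero SLE$_6$ martingale observable with a singularity of order less than $2$. We prove that the only such observables are the multiples of $\varphi'$, and these are excluded by the $120^\circ$ symmetry. This use of compactness is modeled on \cite{AL}, and the last stage of the classification uses Cardy's link \cite{Cardy2} between radial SLE and the Sutherland operator \cite{Suth}. A boundary value problem for $\dbar$ then gives the rate.

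\section{The Flower Models}
\subsection{Setup, Definitions and the Model}

We identify the hexagons of the regular tiling with the sites of the triangular lattice of unit spacing.

\begin{defn}
A \emph{floral arrangement} is a set of pairwise non--adjacent hexagons, the \emph{irises}, each carrying a parameter $s\in[0,\frac13]$. The six neighbors of an iris are its \emph{petals}. All hexagons other than irises are colored blue or yellow by independent fair coins. Given these colors, the irises are independent, with the following laws.
\begin{itemize}
\item If three petals are yellow and exactly one pair of these is adjacent (a \emph{trigger}), the iris is blue or yellow with probability $\frac12$.
\item Otherwise it is blue or yellow with probability $a=\frac12(1-3s)$ each, and is split in each of three ways with probability $s$. The blue halves of the three splittings touch the petals $\{1,2,3,4\}$, $\{3,4,5,6\}$ and $\{5,6,1,2\}$. The yellow halves touch the opposite quadruples.
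\end{itemize}
\end{defn}

Throughout, the arrangement and its parameters are invariant under two independent translations and under a rotation of the tiling by $120^\circ$, whose center is the origin. Fix an integer $p$ such that $p\mathbb Z[\tau]$ consists of periods, and put $\Gamma=3p\mathbb Z[\tau]$. The centers of the triangles of $\Gamma$ are then periods as well.

\begin{defn}
The \emph{tile} of an iris is the convex hull of the sites of its petals. A \emph{zigzag} is the triangulation of the tile by the diagonals $\{i,i+3\}$, $\{i,i\pm2\}$, $\{i+3,i+3\pm2\}$, with equal signs. There are six zigzags. Independently for each iris, with probability $3s$ we delete it and insert a uniformly chosen zigzag. The resulting triangulation is $\T$. Lattice edges joining two non--irises are called \emph{permanent}.
\end{defn}

\begin{lemma}\label{zigzag}
Color the sites of $\T$ by fair coins. Given the colors of the non--irises, the monochromatic connections among the petals of the flowers have the same joint law as in the flower model.
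\end{lemma}

\begin{proof}
It suffices to treat one flower. If the petals form at most two monochromatic arcs there is nothing to check. If they form four, exactly one color is connected across the tile, and the cyclic sequence of arc lengths is $(1,1,1,3)$, $(1,2,1,2)$ or $(1,1,2,2)$.

In the first two cases one color consists of two single petals. Exactly one splitting joins them. Every diagonal belongs to exactly two zigzags, so the probability of this connection is $a+s$ in both models. The third case is the trigger. There a reflection exchanges the colors of the petals and preserves the law of the tile, so the probability is $\frac12$ in both models.

If the petals alternate, all three of a given color are joined with probability $a$ in both models. Each of the other three outcomes joins a pair $\{i,i+2\}$ and the opposite pair. It is produced by one splitting and by two zigzags, so it has probability $s$ in both.
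\end{proof}

From now on we work on $\T$. Probabilities include the average over $\T$ unless we say that $\T$ is fixed. We write $B_r$ for the disk of radius $r$ about the origin. Disks, annuli and curves are tacitly replaced by lattice approximations within bounded distance.

\subsection{Scaling Limit and Statement of Main Theorem}

A \emph{lattice domain} $\Omega$ is the interior of a simple cycle of $\T$. Some of the tiles meeting this cycle may be \emph{frozen} in prescribed states, and the other tiles are random. We mark three boundary edges $u_1,u_2,u_3$, in counterclockwise order. They divide the boundary sites into three arcs, of which $\mathscr A_j$ is the one opposite $u_j$.

\begin{defn}\label{H}
Consider the self--avoiding paths which join the two arcs meeting at $u_j$ and whose intermediate sites are interior and blue. For an edge $e$, let $H_j(e)$ be the probability that one of them contains $e$ or separates $e$ from $\mathscr A_j$. Put $F=\sum_j\tau^jH_j$.
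\end{defn}

For fixed $\T$ this makes sense on all edges. After averaging we use it on permanent edges. If $e$ is a boundary edge, then by Lemma \ref{zigzag} the nonzero $H_j(e)$ are the two crossing probabilities of the flower model in the quadrilateral with corners $u_1,u_2,u_3,e$. In the interior, these are the functions of \cite{CL} up to conventions: we evaluate them on edges, and we read self--avoidance in $\T$.

\begin{thm}\label{main}
Consider a periodic floral arrangement with $120^\circ$ symmetry and arbitrary parameters in $[0,\frac13]$. Let $\mathcal D$ be a Jordan domain with piecewise $C^2$ boundary, interior angles in $(0,\pi]$, and marked boundary points $a_1,a_2,a_3$. Let $\Omega_N$ be bounded by permanent edges, with no frozen tiles. Suppose that $\partial\Omega_N$ and $N\partial\mathcal D$ can be parametrized so that corresponding points are within distance $C_0$, with $u_j$ corresponding to $Na_j$.

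Then for every $\eps>0$ there is a constant $C$ such that
\[
|H_j(e)-h_j(z)|\le C N^{-1+\eps}
\]
whenever $z\in\overline{\mathcal D}$ is at distance at least $\eps$ from the marks and $e$ is a permanent edge of $\overline{\Omega}_N$ within distance $C_0$ of $Nz$. In particular, Cardy's formula holds with error $O(N^{-1+\eps})$.
\end{thm}

The exponent is optimal. As $z$ moves along any boundary arc of positive length, $\varphi(z)$ sweeps out a fixed segment, while $F$ takes only $O(N)$ values. So the error is at least $c/N$ for some $z$ on that arc.

\section{Rims}
\subsection{Color Switching and Orthogonality}

Consider a finite triangulation of the oriented sphere whose sites are partitioned into connected \emph{blocks}. Color the blocks by independent fair coins. Unless stated otherwise, the blocks are single sites.

To a directed edge we associate the triangle on its right, whose third vertex is the \emph{apex}. The edge is \emph{active} if this triangle meets three blocks, both ends are blue, and the apex is yellow. Two active edges are equivalent if the vertices of their triangles can be matched by three monochromatic paths, no two of which meet the same block. This means that the apexes are in one yellow cluster and that, after the blocks are contracted, the edges are in one $2$--connected component of the blue graph. The equivalence classes are called \emph{rims}.

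When the blocks are single sites, the rims are the boundaries of the faces of the blue $2$--connected components, blue triangles excepted. Thus a rim is a directed simple cycle or a bridge taken in both directions. A directed simple cycle with a site on its right is a rim exactly when it is blue and has no \emph{bypass}, that is, no blue path on its right joining two different sites of the cycle; compare \cite[Section 2.3]{OV}. This event does not involve the sites on its left.

A \emph{weight} is a complex function $c$ on directed edges such that $c(e_{k+1})=\bar\tau c(e_k)$ whenever $e_0,e_1,e_2$ run clockwise around a triangle. We write $c(\gamma)=\sum_{e\in\gamma}c(e)$. The following is \cite[Proposition 2.2]{OV}, extended to blocks. We prove it by color switching \cite{ADA,Smir}.

\begin{lemma}\label{orth}
For any weights $c,c'$,
\[
\EE\sum_{\text{rims }\gamma}c(\gamma)\overline{c'(\gamma)}=\frac18\sum_e c(e)\overline{c'(e)},
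\]
where $e$ runs over the directed edges whose triangle meets three blocks.
\end{lemma}

\begin{proof}
The right side is the contribution of pairs of edges of the same triangle. Let $t\ne t'$ be triangles with clockwise edges $e_k,e'_k$ and apexes $x_k,x'_k$. Three disjoint paths between them reverse the cyclic order, so they match $x_i$ with $x'_{m-i}$ for some $m$ modulo $3$. We claim that the probability of such paths is the same number $q_m$ for all six non--constant assignments of colors to the paths.

It suffices to switch the third color when the first two differ. Follow the interface which leaves $t$ between the first two vertices. It is confined between the first two paths, so it reaches $t'$ without touching a block of the third path. Its two sides can replace the first two paths. Reversing the colors of all untouched blocks is therefore a bijection between the two events.

Hence $e_k$ and $e'_l$ are equivalent with probability $q_{k+l}$. The pair $t,t'$ contributes a multiple of $\sum_{k,l}\tau^{l-k}q_{k+l}$, which is zero.
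\end{proof}

A function $\theta$ on directed edges which sums to zero around every triangle has the form $c+\overline{c'}$ for two weights. Hence
\begin{equation}\label{bessel}
\EE\sum_\gamma|\theta(\gamma)|^2\le\sum_e|\theta(e)|^2 .
\end{equation}
Prescribing the colors of $k$ blocks costs at most a factor $2^k$ in this bound.

\subsection{Critical Estimates}

The following estimates are proved in Appendix 1. An \emph{arm} is a monochromatic path across an annulus, and multiple arms are disjoint.

\begin{prop}\label{crit}
There are $C,\alpha>0$ such that the following hold for $1\le r\le R$.
\begin{itemize}
\item[(a)] For every fixed $\T$, an annulus of radii $r,R$ has an arm with probability at most $C(r/R)^\alpha$.
\item[(b)] For every fixed $\T$, two crosscuts of a lattice domain at extremal distance $\lambda$ are joined by a monochromatic path of interior sites with probability at most $Ce^{-\alpha\lambda}$.
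\item[(c)] Five arms with colors $BBYBY$ have probability at most $C(r/R)^2$. Six arms with colors $BBYBBY$ have probability at most $C(r/R)^{2+\alpha}$.
\item[(d)] In any half--plane, an interface crosses a half--annulus of radii $r,R$ centered on the boundary with probability at most $Cr/R$.
\end{itemize}
\end{prop}

For fixed $\T$ the inequalities of Harris, BK and Reimer apply, and (a) has the usual consequences. An annulus of fixed shape contains a circuit of either color with probability bounded below. Its maximal number of disjoint arms has bounded moments of all orders. By Menger's theorem and the bounded degrees, so do the numbers of rims and interfaces which cross it.

We can also \emph{insert} a yellow circuit in such an annulus. By Harris' inequality and Strassen's theorem, the coloring $\omega$ can be coupled with a coloring $\omega'$ conditioned to contain the circuit, so that $\omega'$ arises from $\omega$ by turning some sites of the annulus yellow. The law of $\omega'$ has bounded density. The same applies to blue.

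\subsection{Local Sums along Rims}

Fix $\T$, a weight with $|c|\le1$, and a large integer $M$. For a square $S$, let $\mathcal O(S)$ be the supremum of $|c(\gamma\cap S)|$ over all rims $\gamma$ of all colored triangulated spheres which agree with our configuration on the concentric square $MS$. This variable depends only on the colors in $MS$, and it is subadditive under subdivision of $S$.

\begin{lemma}\label{local}
If $S$ has side $r\ge1$, all moments of $\mathcal O(S)/r$ are bounded, uniformly in $S$, $c$ and $\T$.
\end{lemma}

\begin{proof}
We start with the first moment. Reveal the boundary of $MS$, follow each interface from it until it returns or reaches $3S$, and delete the triangles visited. What remains around $2S$ is a disk $\Lambda$ with unrevealed interior, whose boundary consists of $k$ monochromatic arcs. By BK, $\EE\,8^k\le C$ if $M$ is large.

For any completion outside $\Lambda$, take as blocks the clusters of the closed exterior which meet $\partial\Lambda$, each together with the islands it encloses. The rims of this block model, restricted to $2S$, depend on the completion only through a non--crossing partition of the arcs. There are at most $4^k$ such partitions.

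Edges of $2S$ which are equivalent in the block model are equivalent in the original one. Conversely, consecutive edges of an original rim in $2S$ remain equivalent, since the rest of the cycle avoids their common site. So $\gamma\cap S$ is the trace on $S$ of at most $1+X$ block rims, where $X$ is the maximal number of disjoint blue arms of $2S\setminus S$. By Cauchy--Schwarz and \eqref{bessel},
\[
\EE\,\mathcal O(S)\le\big(\EE(1+X)\big)^{1/2}\big(Cr^2\,\EE\,8^k\big)^{1/2}\le Cr .
\]

Now fix $j\ge3$. Let $m(r)$ be the supremum of $t^j\PP(\mathcal O(S)>tr)$ over $t$ and over squares of side $r$; it is finite because $\mathcal O(S)\le Cr^2$. Cut $S$ into $n^2$ squares and sort these into $M'=(M+1)^2$ independent families. Suppose that $\mathcal O(S)>tr$. Then either $j$ members of one family exceed $tr/(2n^2)$, or some square exceeds $tr/(2jM')$. The first event has probability at most $C_nt^{-j}$, by Markov's inequality. Therefore
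\[
m(r)\le C_n+n^2(2jM'/n)^j\,m(r/n).
\]
For large $n$ the coefficient is less than $\frac12$, so $m$ is bounded.
\end{proof}

\subsection{Rims on a Cylinder}

Call a weight \emph{periodic} if $c(e)$ is determined by $e$ and by $\T$ within bounded distance of $e$, in a $\Gamma$--invariant way. Let $\mathcal E(c,c')$ be the mean per unit area of $\frac18\sum c(e)\overline{c'(e)}$. Let $\mathcal E_R(c,c')$ be the mean per unit area of $\sum c(\gamma)\overline{c'(\gamma)}$ over the rims in the plane of diameter at most $R$.

By Proposition \ref{crit}(a), whether a given cycle is a rim is decided nearby with high probability. So Lemma \ref{orth}, applied to large disks closed up into spheres, gives $\mathcal E_R(c,c)\le\mathcal E(c,c)$. Thus $\mathcal E_R$ has a limit $\mathcal E_\infty$, and the Hermitian form $\mathcal Q=\mathcal E-\mathcal E_\infty$ is nonnegative.

\begin{prop}\label{rank}
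The form $\mathcal Q$ has rank at most one.
\end{prop}

\begin{proof}
Work on the cylinder $\mathbb C/L\mathbb Z$, where $L\in3p\mathbb N$ tends to infinity. By Lemma \ref{orth} in long capped pieces, $\mathcal E(c,c)$ is the mean per unit area of $\sum|c(\gamma)|^2$ over all rims of the cylinder. Consider the rims of diameter at least $L/4$ whose top lies in a given band of height $L$. Their number has bounded moments, and their heights divided by $L$ have exponential tails. By Lemma \ref{local}, $\max|c(\gamma)|/L$ over these rims has bounded moments too.

\smallskip\noindent\emph{Contractible rims.} We claim that those of diameter greater than $R$ contribute $o(1)$ as $L\to\infty$ and then $R\to\infty$. The contractible rims then contribute $\mathcal E_\infty(c,c)+o(1)$ in total.

Call a contractible cycle \emph{tame} if its lift has diameter at most $L/\delta$ and is at distance at least $\delta L$ from its translates. If it is a rim, it has no bypass within distance $\delta L/3$ of the disk it bounds, and this neighborhood embeds in the plane. By Harris' inequality, a yellow circuit in the neighborhood excludes all other bypasses with probability at least $c_\delta$. So tame rims of diameter greater than $R$ contribute at most $C_\delta(\mathcal E_\infty-\mathcal E_R)(c,c)$.

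A lift of diameter greater than $L/\delta$ forces a great height or many disjoint arms in some annulus of size comparable to $L$. If a lift comes within $\delta L$ of a translate, there are six arms $BBYBBY$ from scale $\delta L$ to scale $L/10$. Indeed, the two lifts supply four blue arms. If their right sides are their interiors, each contains a yellow arm. Otherwise two yellow arms separate them, since a local blue connection would give a bypass. By Proposition \ref{crit}(c), this happens in a given band with probability $O(\delta^\alpha)$. So non--tame rims have small probability when $\delta$ is small, and the moment bounds prove the claim.

\smallskip\noindent\emph{Essential rims.} Let $\nu_+$ be the intensity measure, per height $L$, of $c(\gamma)/L$ for the essential rims whose right side is below them. Define $\nu_-$ likewise for those whose right side is above. The total masses are bounded above. They are bounded below because there is a rim between any blue essential circuit and any yellow one. We claim that for every $\eps>0$,
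\begin{equation}\label{conc}
\kappa_L:=\nu_+\otimes\nu_-\{(x,y):|x+y|>\eps\}\longrightarrow0 .
\end{equation}

Let $r=\rho L$ with $\rho$ small. Consider pairs $(\gamma_+,\gamma_-)$ of the two kinds such that $\gamma_+$ has a highest site in $[0,r]\times[-2r,-r]$ and $\gamma_-$ has a lowest site in $[0,r]\times[r,2r]$. The two rims are determined in disjoint half--cylinders, and the band between them is unconditioned. Call the pair \emph{clear} if the band contains no yellow arm from $B_{10r}$ to $\partial B_{Kr}$. For a large fixed $K$ this has conditional probability at least $\frac12$. So the expected number of clear pairs with $|c(\gamma_+)+c(\gamma_-)|>\eps L$ is at least a constant times $\rho^4\kappa_L$.

Insert a yellow circuit in $B_{9r}\setminus B_{4r}$, obtaining $\omega'$, and let $Y$ be its cluster. For a clear pair, $Y$ contains all apexes of $\gamma_\pm$, and it meets the closed band only within $B_{Kr}$. Let $\mathcal R$ be the set of rims of $\omega'$ which contain an edge of $\gamma_\pm$ outside $B_{2Kr}$.

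A member of $\mathcal R$ is also blue in $\omega$, so it stays in the closed band, since $\gamma_\pm$ have no bypass. Its apexes lie in $Y$, so all its edges outside $B_{(K+1)r}$ belong to $\gamma_\pm$. It is contractible because $Y$ joins the two sides of the band, and it must therefore cross $B_{2Kr}\setminus B_{(K+1)r}$. Let $S$ be the square circumscribed about $B_{2Kr}$. Outside $S$ the members of $\mathcal R$ partition $\gamma_+\cup\gamma_-$, and hence
\[
|c(\gamma_+)+c(\gamma_-)|\le\sum_{\gamma\in\mathcal R}|c(\gamma)|+|\mathcal R|\,\mathcal O(S,\omega')+2\,\mathcal O(S,\omega).
\]
Here $|\mathcal R|$ has bounded moments. By the first part of the proof, the sum is $o(L)$ in probability. By Lemma \ref{local}, the other terms exceed $\eps L/2$ with probability at most $C_\eps\rho^{10}$. These bounds hold for all pairs at once, and the number of pairs has bounded second moment. So Cauchy--Schwarz gives $\rho^4\limsup\kappa_L\le C_\eps\rho^5$, which proves \eqref{conc}.

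Along a subsequence, $\nu_\pm$ therefore concentrate at two points $\pm\beta(c)$. Do this for two weights at once, and let $m$ be the limit of the total mass. The moment bounds give $\mathcal Q(c,c')=m\,\beta(c)\overline{\beta(c')}$ on their span.
\end{proof}

\begin{cor}\label{null}
If a periodic weight satisfies $c(\tau e,\tau\T)=\bar\tau c(e,\T)$, then $\mathcal Q(c,c)=0$.
\end{cor}

\begin{proof}
Write the displacement along an edge as $c_++\overline{c_-}$, with periodic weights $c_\pm$. On each triangle $|c_+|^2-|c_-|^2$ is a positive multiple of the area. Rims in the plane have zero displacement, so $\mathcal E_\infty(c_+,c_+)=\mathcal E_\infty(c_-,c_-)$, and hence $\mathcal Q(c_+,c_+)>0$. Rotation multiplies $c_+$ by $\tau$ and preserves $\mathcal Q$, so $\mathcal Q(c,c_+)=0$. Now use Proposition \ref{rank}.
\end{proof}

\section{Convergence to Cardy--Carleson Functions}
\subsection{Strands and Peeling}

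We use the loop representation of \cite{KhS}. Given $\T$ and an edge $e$ of $\overline\Omega$, choose uniformly a set of dual half--edges in $\Omega$ which has odd degree exactly at the midpoints of $u_1,u_2,u_3,e$. It consists of loops and two paths. Pieces of these are called \emph{strands}. One path links $e$ to a mark $u_j$, and we call $\tau^j$ the \emph{label} of $e$. The label of $u_j$ itself is $\tau^j$.

Outside a disk containing $e$, the strands are the interfaces of a \emph{twisted coloring}. This is a fair coloring of the double cover, with opposite colors on the two sheets, whose boundary colors change exactly at the marks. Its law does not depend on $e$. On simply connected subsets it is an ordinary coloring.

To \emph{peel} at a mark, we follow its strand through one triangle, freeze the tile concerned, and delete the triangle. We keep the component containing a given target. If the third vertex is interior, the mark moves to either of the other two edges with probability $\frac12$. Otherwise the step is forced. If the component kept no longer has three marks, we say that the domain is \emph{dead}. All its edges then have the same label.

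Let $\gamma$ be the path closest to $\mathscr A_3$ among those defining $H_3$, directed with $\mathscr A_3$ on its right. Complete $\Omega$ to a sphere, absorbing the new sites into the three arcs so that these become blocks which meet in one outer triangle. Color $\mathscr A_3$ yellow and the other two arcs blue. Then $\gamma$, together with an edge of the outer triangle, is a rim.

\begin{lemma}\label{loop}
Fix $\T$. Then $F(e)$ is the expected label of $e$. If $e_0,e_1,e_2$ run clockwise around a triangle $t$ and $p_k=\PP(e_k\in\gamma)$, then
\begin{equation}\label{incr}
F(e_l)=\mathrm{const}+\sum_kp_k\tau^{k-l}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{incr} for the expected label, by induction on the number of triangles. It is clear if $\Omega=t$. Otherwise peel, with target $t$, at a mark which is not on $t$.

The number $p_k$ is the probability of three disjoint paths from $t$ to the three arcs, with a specified matching. By the proof of Lemma \ref{orth}, we may compute it with different colors on the two arcs at this mark, and the path to the third arc then avoids the site revealed. So $p_k$ is the average of its values after the step, and it is zero on death. The same is true of differences of expected labels. This completes the induction.

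Taking real parts shows that $\PP(e_l\text{ is linked to }u_3)-p_l$ does not depend on $l$. By Definition \ref{H}, neither does $H_3(e_l)-p_l$. Both functions of $e$ vanish at $u_1$, so they agree. The same argument applies to $H_1$ and $H_2$.
\end{proof}

\begin{remark}\label{fail}
Let $\Omega$ be a single tile with boundary edges $e_k$, $k\in\mathbb Z/6$, in counterclockwise order, and mark $u_2=e_{-1}$, $u_3=e_0$, $u_1=e_1$. The probabilities in Lemma \ref{zigzag} give $\sum_ke^{ik\pi/3}F(e_k)=-\frac32s$. So the exact contour identity of \cite{KhS} fails for $s>0$.
\end{remark}

\begin{defn}
A \emph{local functional} is a finite sum $\Phi(\Omega)=\sum_eb(e)F(e)$ over permanent edges, with $\sum_e b(e)=0$. It is \emph{of $\dbar$--type} if $b(\tau e)=\tau b(e)$. In that case $\Phi(\tau\Omega)=\tau\Phi(\Omega)$.
\end{defn}

A local functional is a martingale under peeling outside a disk containing its support, with value $0$ on death.

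Fix a permanent edge $e_*$. Define $f(x)=\frac13\sum_kF(x+\tau^ke_*)$ for $x\in\Gamma$, and interpolate linearly on the triangles of $\Gamma$. On the triangle with vertices $x_0+\tau^kw$ we have
\[
\dbar f=(3\bar w)^{-1}\sum_k\tau^kf(x_0+\tau^kw).
\]
This is a translate of one of two functionals of $\dbar$--type.

\subsection{The Scaling Limit}

\begin{prop}\label{cardy}
We have $\sup_e|F(e)-\varphi(e)|\to0$ along any sequence of marked lattice domains in which the distance $n$ from $\varphi^{-1}(0)$ to the boundary tends to infinity.
\end{prop}

\begin{proof}
Recenter by a period, rescale by $n$, and pass to a subsequence along which $\varphi^{-1}$ converges locally uniformly. If $\gamma$ passes between two nearby edges, there are monochromatic interior paths from there to all three arcs. By Proposition \ref{crit}(a,b), the functions $F\circ\varphi^{-1}$ are therefore asymptotically equicontinuous on the closed triangle. Any limit maps each side into itself. By the argument principle it is the identity, provided that it is holomorphic.

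Let $\Phi$ be of $\dbar$--type. It is a combination of sums $\sum_k\tau^k(F(\tau^ke)-F(\tau^{k+1}e))$. Join $e$ to $\tau e$ by a chain of triangles, use \eqref{incr}, and symmetrize over the rotations. For fixed $\T$ this gives $\overline\Phi=\EE\,c_0(\gamma)$, where $c_0$ is a local weight with $c_0(\tau e,\tau\T)=\bar\tau c_0(e,\T)$.

Let $c$ be the sum of the $\Gamma$--translates $c_x$ of $c_0$. For a smooth real $\chi$ with compact support in the limiting domain, put $c^\chi=\sum_x\chi(x/n)c_x$. Lemma \ref{orth} on the completed sphere gives
\[
\EE\sum_{\text{rims }\gamma'}|c^\chi(\gamma')|^2=n^2\,\mathcal E(c,c)\int\chi^2+o(n^2).
\]
The rims of diameter at most $R$ in the bulk contribute the same expression with $\mathcal E_R$ in place of $\mathcal E$. By Corollary \ref{null} they exhaust the sum as $R\to\infty$. Hence $\EE|c^\chi(\gamma)|^2=o(n^2)$. Applied to $\dbar f$, this says that $\dbar[f(n\,\cdot)]\to0$ as a distribution. So the limit is holomorphic.
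\end{proof}

For a simply connected marked domain $\Omega\ni0$, let $g:\Omega\to\mathbb D$ be conformal with $g(0)=0$ and $g'(0)=1/r(\Omega)>0$. Let $e^{i\theta_j}$ be the images of the marks, with $\theta_1<\theta_2<\theta_3<\theta_1+2\pi$. Marked domains \emph{converge} if $g^{-1}$ converges locally uniformly and the $e^{i\theta_j}$ converge. States in which two marks collide are identified with the dead state.

\begin{cor}\label{sle}
If rescaled lattice domains converge to $\Omega$, then the strand from any mark converges, up to the time of death, to radial SLE$_6$ aimed at $0$.
\end{cor}

\begin{proof}
Until death the strand is the chordal interface aimed at another mark. An unforced crossing of an annulus requires an arm of unrevealed sites, so Proposition \ref{crit}(a) gives Condition G2 of \cite{KeS}. By the main theorem of that paper the curves are tight in conformal coordinates, every limit is a Loewner curve, and the driving functions converge along with the curves.

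We identify the half--plane driving function $W$ as in \cite{Werner}. Let $\mathsf C$ be Cardy's function, so that $\mathsf C'(v)$ is proportional to $(v(1-v))^{-2/3}$. Put $x=-v\lambda$ and $x'=(1-v)\lambda$. By Proposition \ref{cardy}, the following process is a martingale when stopped on leaving a fixed bounded set:
\[
\mathsf C\Big(\frac{W_t-g_t(x)}{g_t(x')-g_t(x)}\Big)=\mathsf C(v)+\frac{\mathsf C'(v)}{\lambda}W_t+\frac{\mathsf C''(v)}{2\lambda^2}(W_t^2-6t)+O(\lambda^{-3}).
\]
Letting $\lambda\to\infty$ shows that $W/\sqrt6$ is a Brownian motion. Finally, chordal and radial SLE$_6$ agree until their targets are separated \cite{LSW}.
\end{proof}

Let $J\ni0$ be an analytic Jordan domain with $\overline J\subset\Omega$. We write $\Omega^J$ for the marked domain, possibly dead, obtained by running the three curves in turn until each hits $\overline J$. If $D\supset\overline J$ is another such Jordan domain, $\Omega^J\wedge D$ is the component of $0$ in $\Omega^J\cap D$, with the same marks.

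These definitions apply both on the lattice and in the continuum. SLE$_6$ enters $J$ as soon as it touches it, and the tips are accessible through $J$. So by Corollary \ref{sle} the lattice pair $(\Omega^J,\Omega^J\wedge D)$ converges in law to the continuum pair. On the lattice the order of peeling is irrelevant. Hence $(\Omega^J)^{J'}$ has the law of $\Omega^{J'}$ whenever $\overline{J'}\subset J$.

\section{Approximate Cauchy--Riemann Relations}

Fix a local functional $\Phi$. For $r$ larger than a constant $r_0$, let $M(r)$ be the supremum of $|\Phi(\Omega)|$ over the marked lattice domains containing $B_r$. The heart of the paper is the following estimate.

\begin{thm}\label{decay}
For every $x<1$ we have $M(r)=O(r^{-x})$. If $\Phi$ is of $\dbar$--type, this holds for every $x<2$.
\end{thm}

\subsection{Outer Patterns}

Let $D\subset\Omega$ be a disk about $0$ containing the support of $\Phi$. The \emph{outer pattern} at $D$ records which edges of $\partial D$ carry strands, and how these are linked outside $D$ to one another and to the marks. If two marks are linked outside $D$, we record only that the pattern is dead.

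\begin{lemma}\label{pattern}
Fix $y<2$.
\begin{itemize}
\item[(a)] In a twisted coloring, more than three strands cross $B_R\setminus B_r$ with probability at most $C(r/R)^y$.
\item[(b)] If $\xi$ is the outer pattern at $B_r$, then $\Phi(\Omega)=\EE\,\phi(\xi)$ for a function $\phi$ which does not depend on $\Omega$ and vanishes on the dead pattern. Moreover
\[
\phi(\xi)=\EE\,\Phi(\Omega^*)+O(r^{-y}),
\]
where $\Omega^*$ is a random marked subdomain of $B_r$, possibly dead, which fails to contain $B_{2^{-k}r}$ with probability at most $C2^{-ky}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The number of crossing strands is odd, so there are at least five. If $\eta$ is one of them, there are three arms of alternating colors which avoid the sites beside $\eta$. The complement of $\eta$ in the annulus is simply connected, so the conditional probability of these arms is the same as in an ordinary coloring. The probability that $\eta$ is an interface is also the same. In an ordinary coloring, the two sides of $\eta$ and arms $BYB$ form the pattern $BBYBY$. Sum over $\eta$, and use Proposition \ref{crit}(c) together with H\"older's inequality for the number of crossing interfaces.

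(b) The labels are determined by $\xi$ and the configuration in $B_r$. Peel all strands entering $B_r$ until they reach $B_{r/2}$, then $B_{r/4}$, and so on, revealing the discarded parts completely. Stop at the first stage with at most three marks left. If these are linked to $u_1,u_2,u_3$, they are in counterclockwise order and they define $\Omega^*$. Otherwise all labels are equal, and $\Omega^*$ is dead. Part (a) gives the tail bound. It also bounds the probability of reaching scale $r_0$, which accounts for the error term.
\end{proof}

We say that $\Omega'$, with uniformizing map $\tilde g$, is \emph{$\delta$--close} to $\Omega$ if it contains $g^{-1}(\overline B_{1-\delta})$, if $|\tilde g-g|\le\delta/2$ on that set, and if the images of corresponding marks are within distance $\delta$. The next lemma is proved in Appendix 2.

\begin{lemma}\label{stable}
There is a $\beta>0$ such that the following holds for small $\delta$, for lattice domains with $r(\Omega)$ large in terms of $\delta$, and for disks $D\subset B_{r(\Omega)/8}$.
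\begin{itemize}
\item[(a)] If two of the $e^{i\theta_j}$ are within distance $\delta$, the outer pattern is dead except with probability $C\delta^\beta$.
\item[(b)] If $\Omega'$ is $\delta$--close to $\Omega$, the two configurations can be coupled to agree in $D$, with equal outer patterns except with probability $C\delta^\beta$.
\end{itemize}
\end{lemma}

\subsection{A Liouville Theorem}

\begin{defn}
Let $U$ be a disk about $0$. The class $\mathcal K(U,x)$ consists of the complex functions $\Psi$ of marked domains $\Omega$, with $0\in\Omega\subset U$, which have the following properties.
\begin{itemize}
\item[(i)] $\Psi$ is continuous, with value $0$ at the dead state, and $|\Psi(\Omega)|\le Cr(\Omega)^{-x}$.
\item[(ii)] $\Psi(\Omega;u_2,u_3,u_1)=\bar\tau\,\Psi(\Omega;u_1,u_2,u_3)$.
\item[(iii)] $\Psi$ is a martingale along SLE$_6$ from each mark, stopped away from $0$.
\item[(iv)] For all $\Omega$ and $D$, and every $h$ univalent near $0$ with $h(0)=0$,
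\[
\EE\,\big|\Psi(\Omega^{h(B_\rho)})-\Psi(\Omega^{h(B_\rho)}\wedge D)\big|\longrightarrow0\qquad\text{as }\rho\to0.
\]
\end{itemize}
\end{defn}

We do not assume that $\Psi$ is conformally covariant. However, the conditions are linear, and they are preserved under composition with conformal maps fixing $0$. Put
\[
w(\theta)=\prod_{j<k}\sin^{1/3}\frac{\theta_k-\theta_j}2,\qquad
\Psi_0(\Omega)=\frac{w(\theta)}{r(\Omega)}\,e^{-i(\theta_1+\theta_2+\theta_3)/3}.
\]
By the Schwarz--Christoffel formula, $\Psi_0$ is a constant multiple of $\varphi'(0)$.

\begin{thm}\label{liouville}
If $x<2$, every element of $\mathcal K(U,x)$ is a multiple of $\Psi_0$.
\end{thm}

\begin{proof}
Fix $0<x_0<y<2$ and consider exponents $x\le x_0$.

\smallskip\noindent\emph{Step 1: H\"older continuity.} We show that there is an $\eta>0$, depending only on $x_0$ and $y$, such that for $0\le x\le x_0$ and $\Psi\in\mathcal K(U,x)$,
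\begin{equation}\label{holder}
|\Psi(\Omega)-\Psi(\Omega')|\le C\delta^\eta r^{-x}
\end{equation}
whenever $\Omega'$ is $\delta$--close to $\Omega$ and $r=r(\Omega)$.

Let $D=B_{r/8}$ and $J_k=2^{-k}D$. Put
\[
\Omega_k=\Omega^{J_k},\qquad\hat\Omega_k=\Omega_k\wedge D,\qquad\eps_k=\EE|\Psi(\Omega_k)-\Psi(\hat\Omega_k)|.
\]
On the lattice, continue the explorations of $\Omega_k$ and $\hat\Omega_k$ with the same colors. Then $(\hat\Omega_k)^{J_{k+1}}=\hat\Omega_{k+1}$ unless a strand returns to $\partial D$. Such a return is a fourth crossing, so by Lemma \ref{pattern}(a) it has probability at most $C2^{-ky}$. This coupling passes to the limit. Applying (iii) to both domains gives
\[
\eps_k\le\eps_{k+1}+C2^{-k(y-x)}r^{-x}.
\]
By (iv), $\eps_k\to0$. Summing, we get $\eps_k\le C2^{-k(y-x)}r^{-x}$. The same holds for $\Omega'$.

By Lemma \ref{stable}(b), the laws of $\hat\Omega_k$ and $\hat\Omega'_k$ are within $C\delta^\beta$ in total variation on the lattice, and hence also in the limit. Using (iii) again,
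\[
|\Psi(\Omega)-\Psi(\Omega')|\le C\big(2^{-k(y-x)}+\delta^\beta2^{kx}\big)r^{-x}.
\]
Taking $2^{ky}$ of order $\delta^{-\beta}$ gives \eqref{holder} with $\eta=\beta(1-x_0/y)$.

\smallskip\noindent\emph{Step 2: Conformal covariance.} We argue by induction on $x$, in steps of $\eta/7$, for all $U$ at once. If $x<0$, then $\Psi(\Omega)=\EE\Psi(\Omega^{B_\rho})\to0$, so $\Psi=0$. Now let $x\ge0$, and assume the theorem for the exponent $x-\eta/7$.

Let $V\subset U$ be a disk about $0$, and let $h:V\to U$ be univalent with $h(z)=z+O(z^2)$. Take $\Omega\subset V$ with $r=r(\Omega)$ small, and put $\delta=r^{1/7}$. By Koebe's estimates, the set $g^{-1}(\overline B_{1-\delta})$ lies in $B_{r/\delta^2}$ and is at distance at least $cr\delta^2$ from $\partial\Omega$. Near this set $|g'|\le C/(r\delta)$. The map $h^{-1}$ moves its points by $O(r^2/\delta^4)=O(r\delta^3)$. So $h(\Omega)$ is $\delta$--close to $\Omega$, and \eqref{holder} gives $\Psi\circ h-\Psi\in\mathcal K(V,x-\eta/7)$. By the induction hypothesis,
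\[
\Psi\circ h-\Psi=b(h)\Psi_0
\]
for a constant $b(h)$ which depends only on the germ of $h$.

Since $\Psi_0\circ h=\Psi_0$, the function $b$ is additive under composition. The $n$th iterate of $h$ is univalent on $B_{c/n}$, with values in $U$. Evaluate the identity for this iterate on $B_{c/n}$ with equally spaced marks. It gives $n^2|b(h)|\le Cn^x$, and so $b(h)=0$.

Now take $h(z)=g^{-1}(z/r)$ on $B_r$. It follows that $\Psi(\Omega)=G(t,\theta)$ depends only on $t=-\log r(\Omega)$ and on the angles.

\smallskip\noindent\emph{Step 3: The spectrum.} Under radial SLE$_6$ from $u_j$ we have $d\theta_j=\sqrt6\,dB$, and $d\theta_k=\cot\frac{\theta_k-\theta_j}2\,dt$ for $k\ne j$. So (iii) gives three equations for $G$, in the sense of distributions. Their average is
\[
\partial_tG+\mathcal LG=0,\qquad
\mathcal L=\sum_j\partial_j^2+\frac13\sum_{j\ne k}\cot\frac{\theta_j-\theta_k}2\,\partial_j=w^{-2}\nabla\!\cdot w^2\nabla .
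\]
A computation gives $\mathcal Lw=-\frac23w$, and hence
\[
w^{-1}\mathcal Lw=-\frac23+\sum_j\partial_j^2+\frac23\sum_{j<k}\cot\frac{\theta_j-\theta_k}2\,(\partial_j-\partial_k)
\]
as operators.

Let $m_\lambda$ be the symmetrization of $e^{i\lambda\cdot\theta}$, where $\lambda_1\ge\lambda_2\ge\lambda_3$ lie in $\mathbb Z-\frac13$. By Stone--Weierstrass, the functions $wm_\lambda$ span a dense subspace of the functions in $L^2(w^2d\theta)$ with the symmetry (ii). The last display shows that $-\mathcal L$ acts on them triangularly in the dominance order, with diagonal entries
\[
\Lambda=\frac23+\sum_j\lambda_j^2+\frac43(\lambda_1-\lambda_3).
\]
It is also symmetric on their span, so this span has a basis of eigenfunctions. For $\lambda=-\frac13(1,1,1)$ we get $\Lambda=1$ and the angular part of $\Psi_0$. In every other case $\Lambda\ge2$.

Let $v$ be one of these eigenfunctions, and put $A(t)=\int G\bar v\,w^2d\theta$. To integrate by parts, cut off where a gap between the angles is of order $\eps$. The function $w^3$ is smooth and is $O(\eps)$ on this layer. So the extra terms are bounded by a constant times the supremum of $|G|$ on the layer, which tends to $0$ by (i). Thus $A'=\Lambda A$. Since $|A|\le Ce^{xt}$ with $x<2$, we have $A=0$ whenever $\Lambda\ge2$. What remains is a multiple of $\Psi_0$.
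\end{proof}

\subsection{Proof of Theorem \ref{decay}}

Let $0<x<y<2$, and suppose that $r^xM(r)$ is unbounded. Then there are scales $n\to\infty$ such that
\[
n^xM(n)\to\infty,\qquad M(r)\le2(n/r)^xM(n)\quad\text{for }r_0\le r\le n.
\]
Put $\Phi_n(\Omega)=\Phi(n\Omega)/M(n)$. For $\rho\le1$, Lemma \ref{pattern}(b) at radius $\rho n$ gives
\begin{equation}\label{phibound}
|\phi|\le C\rho^{-x}M(n).
\end{equation}
By Lemma \ref{stable}, the $\Phi_n$ are therefore asymptotically equicontinuous, and they are small near the dead state. Along a subsequence they converge, locally uniformly, to a function $\Psi$ on the marked subdomains of $\mathbb D$. It satisfies (i) and (ii). It satisfies (iii) by Corollary \ref{sle}.

For (iv), use the same colors in the lattice versions of $\Omega^{h(B_\rho)}$ and $\Omega^{h(B_\rho)}\wedge D$. Their outer patterns at radius $c\rho n$ agree unless a fourth strand crosses from scale $\rho n$ to $n\partial D$. By Lemma \ref{pattern}(a) and \eqref{phibound}, the expectation in (iv) is $O(\rho^{y-x})$. So $\Psi\in\mathcal K(\mathbb D,x)$.

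Next we check that $\Psi\ne0$. Take a domain containing $B_n$ on which $|\Phi|\ge M(n)/2$, and apply Lemma \ref{pattern}(b) at radius $n/2$. The domains $\Omega^*$ which do not contain $B_{2^{-k}n}$ contribute at most $C2^{-k(y-x)}M(n)$. So for a fixed large $k$ there is a domain between $B_{2^{-k}n}$ and $B_n$ on which $|\Phi|\ge M(n)/4$. By compactness, $\Psi$ is not identically zero.

Theorem \ref{liouville} now gives $\Psi=b\Psi_0$ with $b\ne0$. If $x<1$, this contradicts (i). If $\Phi$ is of $\dbar$--type, then $\Psi(\tau\Omega)=\tau\Psi(\Omega)$, whereas $\Psi_0(\tau\Omega)=\bar\tau\Psi_0(\Omega)$. This is again a contradiction. \qed

\subsection{Proof of Theorem \ref{main}}

Here $\lesssim$ denotes an inequality up to a factor $C_\eps N^\eps$, for every $\eps>0$. For $z\in\overline{\mathcal D}$ put
\[
d=\operatorname{dist}(z,\partial\mathcal D)+N^{-1},\qquad\varrho=\min_j|z-a_j|+N^{-1},
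\]
and let $\pi/k$ be the angle at the nearest mark. Thus $k\ge1$.

\smallskip\noindent\emph{The probability of survival.} We claim that
\begin{equation}\label{survive}
\PP(\text{the strands from all three marks come within }CNd\text{ of }Nz)\lesssim\frac d\varrho\,\varrho^{k/3}.
\end{equation}
Between the scales $CNd$ and $cN\varrho$ only one arc $\mathscr A_j$ is present. The strand from $u_j$ cannot touch it, since that would cut off another mark. So this strand crosses these scales as an interface between interior sites. The domain satisfies an exterior disk condition. For fixed $K$ and $C\le r\le cN/K^2$, the part of $\Omega_N$ in the annulus of radii $r,Kr$ therefore lies in a half--plane whose boundary passes within $r$ of the center. Proposition \ref{crit}(d) bounds each such crossing by $C/K$. Multiplying over disjoint annuli, with $K$ large, gives the factor $d/\varrho$.

Between the scales $CN\varrho$ and $cN$ about the nearest mark, the other two strands enclose an arm of interior sites. Apart from boundedly many annuli of ratio $K$, this arm lies in a sector of angle arbitrarily close to $\pi/k$. Proposition \ref{cardy} bounds each such crossing by $CK^{-k/3}$. This gives the factor $\varrho^{k/3}$, and \eqref{survive} follows by independence.

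\smallskip\noindent\emph{The errors.} Extend $f$ to the points of $\Gamma$ near the boundary by using the value of $F$ at a nearest permanent edge of $\overline\Omega_N$. Put $f_N(z)=f(Nz)$.

If $Nd$ is large, we peel down to the disk of radius $cNd$ about $Nz$. This bounds a local functional at $Nz$ by $M(cNd)$ times the probability in \eqref{survive}. If $Nd$ is bounded, we move $e$ by adding a short dual path modulo $2$. This changes the label only if all three strands meet that path. So in both cases Theorem \ref{decay} gives
\begin{equation}\label{errors}
|\dbar f_N|\lesssim\frac{\varrho^{k/3}}{Nd\varrho},\qquad
|F(e)-f_N(z)|\lesssim\frac{\varrho^{k/3}}{N\varrho},
\end{equation}
for permanent edges $e$ within bounded distance of $Nz$. On boundary edges, $F$ lies on the appropriate side of the triangle. So for $z\in\partial\mathcal D$ the second bound also controls the distance from $f_N(z)$ to that side.

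\smallskip\noindent\emph{The boundary value problem.} Let $\psi:\mathcal D\to\mathbb D$ be conformal, and put $\zeta_j=\psi(a_j)$. Define
\[
u(\zeta)=c\,(f_N-\varphi)(\psi^{-1}(\zeta))\prod_j(1-\zeta/\zeta_j)^{-1/3},\qquad|c|=1.
\]
By the Schwarz--Christoffel formula, the side corresponding to $\zeta\in\partial\mathbb D$ is parallel to a fixed multiple of $\zeta\prod(1-\zeta/\zeta_j)^{-2/3}$. We can therefore choose $c$ so that $b=u-\overline{\zeta u}$ vanishes wherever $f_N$ lies on that side. In general, $|b|\prod|\zeta-\zeta_j|^{1/3}$ is twice the distance from $f_N$ to the line through that side.

Substitute $u=\overline{\zeta u}+b$ in the boundary term of the Cauchy--Pompeiu formula. The part coming from $\overline{\zeta u}$ is the conjugate of $\frac1{2\pi i}\oint u\,d\zeta/(1-\bar\zeta_0\zeta)$, to which we apply Stokes' theorem. This gives
\[
u(\zeta_0)=-\frac1\pi\iint\frac{\dbar u}{\zeta-\zeta_0}+\overline{\frac1\pi\iint\frac{\dbar u}{1-\bar\zeta_0\zeta}}+\frac1{2\pi i}\oint\frac{b\,d\zeta}{\zeta-\zeta_0}.
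\]
Note that $|1-\bar\zeta_0\zeta|\ge|\zeta-\zeta_0|$. Take $\zeta_0=\psi(z_0)$, where $z_0$ is away from the marks and at distance at least $N^{-1}$ from the boundary.

At a boundary point $a$ of angle $\pi/k$ we have $|\psi(z)-\psi(a)|\asymp|z-a|^k$ and $|\psi'(z)|\asymp|z-a|^{k-1}$ \cite[Theorem 3.9]{Pom}. Since all angles are at most $\pi$, it follows that
\[
\frac{|\psi'(z)|}{|\psi(z)-\psi(z_0)|}\le\frac C{|z-z_0|}.
\]
Change variables and use \eqref{errors}. The parts of the integrals within $N^{-1}$ of a mark contribute $\lesssim N^{-k}\le N^{-1}$. Elsewhere the factor $\varrho^{k/3}$ cancels the singular factor in $u$. Hence
\[
|u(\zeta_0)|\lesssim\frac1N\Big(1+\iint_{\mathcal D}\frac{d^2z}{d\,\varrho\,|z-z_0|}+\int_{\partial\mathcal D}\frac{|dz|}{\varrho\,|z-z_0|}\Big)\le\frac{C\log^2N}{N}.
\]
Thus $|f_N(z_0)-\varphi(z_0)|\lesssim N^{-1}$. The map $\varphi$ is Lipschitz away from the marks, so \eqref{errors} gives $|F(e)-\varphi(z)|\lesssim N^{-1}$, up to and including the boundary. By Lemma \ref{loop}, the $H_j$ are the barycentric coordinates of $F$. The theorem follows. \qed

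\section{Conclusion}

For the flower models, the lack of an exact contour identity costs nothing in the exponent. The error in Cardy's formula is, up to a factor $N^\eps$, no larger than the error made in placing the boundary on the lattice. The result has the following limitations.

1. We have not removed the factor $N^\eps$. The threshold $2$ in Theorem \ref{liouville} is both the five--arm exponent and the second eigenvalue in Step 3, so this would need further analysis. Reflex corners and rough boundaries are covered only by the qualitative Proposition \ref{cardy}.

2. The triggers remain essential. Without them Lemma \ref{zigzag} fails, and exact color switching fails with it. We prove nothing about the full self--dual line of independent bond--triangular models discussed in \cite{CL}.

3. The rotation is used to single out the Euclidean conformal structure, in Corollary \ref{null} and at the end of the proof of Theorem \ref{decay}. Without it we expect Cardy's formula only after a linear change of coordinates.

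\section{Appendix 1: Criticality and Arm Estimates}

We prove Proposition \ref{crit}.

\smallskip\noindent{\bf Proof of (a).} Let $Q$ be a triangulated quadrilateral, and let $h$ be a function on its sites which equals $0$ and $1$ on two opposite sides. Then
\begin{equation}\label{cond}
\PP(\text{a blue path joins these sides})\le C\sum_e(dh(e))^2 .
\end{equation}
An inequality of this kind is proved in \cite{Li}. To see it here, cone each side of $Q$ to a new site. Color blue the new sites of the two given sides, and join them by an edge. Color the other two yellow. Extend $dh$ to have zero sum around each triangle, using only edges at the yellow new sites. On the crossing event, the rim through the edge joining the blue new sites has sum $\pm1$. So \eqref{bessel} gives \eqref{cond}.

Consider an annulus of ratio $e^T$, with $T$ large. Cut it along a given crossing path, and apply \eqref{cond} with $h$ proportional to the logarithm of the radius. An arm of a given color which avoids that path has probability at most $C/T\le\frac12$. Revealing clusters one at a time, we see that the number of yellow crossing clusters has mean at most $2$. Let $X$ be the maximal number of disjoint blue arms. At most two of these arms can touch the neighbors of a given yellow crossing cluster. So BK gives
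\begin{equation}\label{X}
\EE[X;\text{ there is a yellow arm}]\le6 .
\end{equation}

Now take three consecutive such annuli, and cap both ends to obtain a sphere. Let $h$ be the logarithm of the radius, made constant outside the middle annulus. Let $\theta$ be the signed indicator of crossing a dual path from one cap to the other. Subtract its mean on the two end triangles, so that it has zero sum around every triangle. Write $\theta=c+\bar c$ and $dh=c'+\overline{c'}$. Since $dh(\gamma)=0$, the number $c'(\gamma)$ is imaginary, and Lemma \ref{orth} gives
\[
\EE\sum_\gamma\theta(\gamma)\overline{c'(\gamma)}=\frac i4\operatorname{Im}\sum_ec(e)\overline{c'(e)} .
\]
The right side telescopes along the dual path to a nonzero constant times $T$. We also have $|\theta(\gamma)|\le2$ and $\EE\sum|c'(\gamma)|^2\le CT$. By Cauchy--Schwarz, the expected number of rims with $\theta(\gamma)c'(\gamma)\ne0$ is at least a constant times $T$.

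Each such rim is either a blue circuit around the hole, or it runs from the middle annulus to a cap. In the second case both the rim and the cluster of its apexes cross an end annulus. By \eqref{X}, the expected number of these is bounded. For large $T$, the expected number of disjoint blue circuits is therefore bounded below. By BK, so is the probability of one circuit. Independent annuli and color symmetry give (a).

\smallskip\noindent{\bf Proof of (b).} The argument is that of \cite{KeS}. Take a sub--quadrilateral of extremal length greater than $\pi(K+1)^2$. Let $d$ be the infimum of the diameters of the curves in it which join its two sides on $\partial\Omega$. Every crossing in the long direction has diameter greater than $Kd$. Otherwise the Euclidean metric on a disk of radius $(K+1)d$ would contradict the assumed extremal length.

Every such crossing also meets a fixed curve of diameter less than $2d$ which touches $\partial\Omega$. If $d$ is less than a small constant, no path of interior sites can do so. Otherwise (a) bounds the probability by $\frac12$, for $K$ large. Cut the given quadrilateral into pieces of this kind. Alternate pieces involve disjoint sites, and (b) follows.

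\smallskip\noindent{\bf Proof of (c).} The counting idea is from \cite{KSZ}. Call a blue site \emph{special} if it has arms $BBYBY$ to distance $R/2$. In a disk of radius $R/5$, each special site of the central half is adjacent to two different large yellow clusters. The sites adjacent to two given clusters are linearly ordered, and only the first and the last can have three disjoint blue arms. So the expected number of special sites in the central half is bounded. By periodicity, a given site is special with probability $O(R^{-2})$.

Let $\pi(r)$ be the five--arm probability from radius $r$ to radius $R$, and center the disks at the center of the annulus. Fix a large $K$; we may assume that $R\ge4K^2r$. Let $\mathcal X$ be the event that there are five such arms from radius $3r$ and, disjointly, a blue arm between the radii $3r$ and $Kr$ or between $Kr$ and $K^2r$. By Reimer's inequality, $\PP(\mathcal X)\le\pi(3r)/18$.

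Suppose that there are five arms from radius $r$ and that $\mathcal X$ fails. The final portions of the yellow arms outside $B_{3r}$ bound a sector containing the final portion of the lone blue arm. By Menger's theorem, some site lies on all blue crossings of this sector. The first such site $v$ has two disjoint blue paths back to $B_{3r}$, and these must stay in $B_{Kr}$. Consequently the lone arm stays in $B_{K^2r}$ until it reaches $v$. The site $v$ is joined within the sector to both yellow arms.

Insert a blue circuit in $B_{2r}\setminus B_r$. It joins the other two blue arms into a path with both ends at radius $R$. Walk from $v$ back to this path, and take the last site which lies on every blue path from $v$ to the outer boundary of the other sector. This site is special and lies in $B_{K^2r}$. Hence
\[
\pi(r)\le\pi(3r)/18+C(r/R)^2,
\]
and iteration gives the five--arm bound. The six--arm bound follows from Reimer's inequality and (a).

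\smallskip\noindent{\bf Proof of (d).} Follow an interface from the circular side of a half--disk of radius $R/2$ until it comes within $2r$ of a given point on the middle half of the diameter. Suppose that it then travels a distance $Kr$ without hitting the diameter. On its final departure it lies on one side of its earlier part, and its far side is an arm of unrevealed sites. For large $K$ this has conditional probability at most $\frac12$.

So the probability that some interface comes within $2r$ of the point is at most twice the expected number of interfaces which end within $Kr$ of it. Sum over $cR/(Kr)$ well separated points. The total is bounded, because the expected number of long interfaces is bounded. For $r$ larger than a constant, each of these events contains a translate by a period of the event in (d). This proves (d). \qed

\section{Appendix 2: Stability of Outer Patterns}

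We prove Lemma \ref{stable}. Distances are measured after mapping to $\mathbb D$. The image of $D$ lies in $B_{1/2}$.

For (a), if the strands from both nearby marks reach $D$, they enclose an arm of interior sites. Proposition \ref{crit}(b) then gives the bound.

For (b), let $K$ be the lattice version of $g^{-1}(B_{1-\delta})$, marked at the angles $\theta_j$. Use the same tiles and twisted colors in the interior of $K$ for all three domains, with corresponding boundary arcs colored alike. It suffices to compare the pattern of $\Omega$ with that of $K$. The argument for $\Omega'$ is the same.

Put $\rho=\delta^{\beta'}$, with $\beta'>0$ small. By (a), we may assume that the marks are at least $\rho^{1/2}$ apart. We exclude two events.

The first is that an arm runs from distance $3\rho$ to distance $\rho^{1/2}/8$ around a mark. This has probability $O(\rho^{\alpha'})$ for some $\alpha'>0$.

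The second concerns the interfaces between interior sites of $K$ which start next to $\partial K$, each stopped at distance $\rho$ from its starting point $z$. We exclude the event that for one of them there is an arm in $\Omega$, from distance $4\delta$ to distance $\rho/2$ around $z$, which avoids the sites beside the interface. The expected number of these interfaces is $O(\rho^{-2})$, by covering $\mathbb D$ with small disks and using BK. Given that a dual path is such an interface, all other sites are unconditioned. So by Proposition \ref{crit}(b), this event has probability $O(\rho^{-2}(\delta/\rho)^{\alpha'})$. This is a positive power of $\delta$ when $\beta'$ is small.

Let $\mathcal C$ be a cluster of interior sites of $K\setminus D$, say blue, which has diameter at least $\rho^{1/2}/2$ and is adjacent to a blue arc of $\partial K$. We claim that $\mathcal C$ is connected in $\Omega\setminus D$ to the corresponding arc of $\partial\Omega$.

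Take an extreme point $z$ of contact of $\mathcal C$ with that arc. It is at distance at least $3\rho$ from the marks, and the boundary of $\mathcal C$ leaves it along one of the interfaces above. Join $z$ to $\partial\Omega$ by a curve of diameter at most $2\delta$. On the blue side of the interface we obtain a quadrilateral bounded by the interface, this short curve, $\partial\Omega$, and the circle of radius $\rho$ about $z$. A yellow path from the short curve to the circle has been excluded. By duality, a blue path joins the blue side of the interface to $\partial\Omega$. This proves the claim.

So every monochromatic connection in $K$, among the boundary arcs and the sites of $\partial D$, is also present in $\Omega$. This remains true on the universal cover of the annulus. There, two terminals of one color are disconnected exactly when a connection of the other color separates them. Hence $\Omega$ has no additional connections, and the two outer patterns coincide. \qed

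\begin{thebibliography}{99}\small

\bibitem{ADA} M.~Aizenman, B.~Duplantier and A.~Aharony, Path--crossing exponents and the external perimeter in 2D percolation, \emph{Phys. Rev. Lett.} {\bf83} (1999).

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} {\bf40} (1987).

\bibitem{BCL1} I.~Binder, L.~Chayes and H.~K.~Lei, On convergence to SLE$_6$, I and II, arXiv:1004.4673 and arXiv:1004.4676.

\bibitem{BCL2} I.~Binder, L.~Chayes and H.~K.~Lei, On the rate of convergence for critical crossing probabilities, arXiv:1210.1917.

\bibitem{BR} I.~Binder and L.~Richards, Power rate of convergence of discrete curves: framework and applications, arXiv:2407.10243.

\bibitem{Cardy} J.~L.~Cardy, Critical percolation in finite geometries, \emph{J. Phys. A} {\bf25} (1992).

\bibitem{Cardy2} J.~L.~Cardy, Stochastic Loewner evolution and Dyson's circular ensembles, \emph{J. Phys. A} {\bf36} (2003).

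\bibitem{CL} L.~Chayes and H.~K.~Lei, Cardy's formula for certain models of the bond--triangular type, arXiv:math-ph/0601023.

\bibitem{HM} U.~T.~Hansen and I.~Manolescu, Universality of large--scale geometry for critical random--cluster models, arXiv:2611.00425.

\bibitem{KeS} A.~Kemppainen and S.~Smirnov, Random curves, scaling limits and Loewner evolutions, \emph{Ann. Probab.} {\bf45} (2017).

\bibitem{KSZ} H.~Kesten, V.~Sidoravicius and Y.~Zhang, Almost all words are seen in critical site percolation on the triangular lattice, \emph{Electron. J. Probab.} {\bf3} (1998).

\bibitem{KhS} M.~Khristoforov and S.~Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612.

\bibitem{LSW} G.~F.~Lawler, O.~Schramm and W.~Werner, Values of Brownian intersection exponents II: Plane exponents, \emph{Acta Math.} {\bf187} (2001).

\bibitem{Li} Z.~Li, Site percolation, random walk and isoperimetric dimension on planar triangulations, arXiv:2612.22187.

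\bibitem{MNW} D.~Mendelson, A.~Nachmias and S.~S.~Watson, Rate of convergence for Cardy's formula, arXiv:1210.4201.

\bibitem{OV} OpenAI, Cardy's formula for critical Poisson--Voronoi percolation, preprint (September 2026), github.com/openai/math.

\bibitem{OS} OpenAI, Square--lattice FK interfaces and nested loops for $1\le q<4$, preprint (September 2026), github.com/openai/math.

\bibitem{Pom} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer (1992).

\bibitem{Smir} S.~Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \emph{C. R. Acad. Sci. Paris S\'er. I} {\bf333} (2001).

\bibitem{Suth} B.~Sutherland, Exact results for a quantum many--body problem in one dimension II, \emph{Phys. Rev. A} {\bf5} (1972).

\bibitem{Werner} W.~Werner, Lectures on two--dimensional critical percolation, in \emph{Statistical Mechanics}, IAS/Park City Math. Ser. {\bf16} (2009).

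\end{thebibliography}

\end{document}
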